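\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[a4paper, textwidth=14.5cm, top=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Pio}{\mathsf{P}}

\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Derivation of a two-phase Darcy law for Stokes flow\\ with a free capillary interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

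\begin{document}
\maketitle

\begin{abstract}
We consider two immiscible viscous fluids in a three-dimensional periodic medium with pores of size $\e$. The fluids obey the Stokes equations and are separated by a free interface with surface tension. Contact lines are absent, as for a completely wetting fluid held to the solid by a wall potential. We prove that for $\e\to0$ the flow converges, with error of order $\e$, to a two-phase Darcy law of Muskat--Leverett type. The capillary pressure and the permeabilities depend on the saturation and are given by cell problems. The result holds for prepared initial interfaces, along any strictly stable branch of capillary equilibria on which both phases are connected, for as long as the macroscopic solution is smooth and stays on that branch. Existence of the microscopic solution on this time interval is part of the conclusion.
\end{abstract}

\section{Introduction}

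In this paper we derive the two-phase Darcy law from the free boundary problem for two Stokes fluids in a periodic porous medium. In this law, which goes back to Muskat and Leverett \cite{Muskat,Leverett}, the fluxes are linear in the two pressure gradients. The permeabilities and the difference of the pressures are functions of the saturation. On the pore scale we take viscosities of order $\e^2$ and a surface tension of order $\e$, so that the capillary number is of order $\e$. The interface is an unknown of the problem. It may move by a fixed fraction of the pore size, and no bound on it is assumed.

The difficulty lies in three different time scales. The interface relaxes in a time of order $\e^2$, the tangential flow crosses a pore in a time of order $\e$, and the saturation changes in a time of order $1$. A direct Gronwall argument therefore loses a factor $e^{C/\e}$. Some auxiliary steps of our proof parallel the argument by which Gahn \cite{Gahn} obtained a Biot law for a thin poroelastic layer. There the velocity of the solid is extended into the fluid and subtracted from the fluid velocity. The difference has homogeneous boundary values and can be treated with cellwise Poincar\'e--Korn inequalities and a Bogovskii operator. Further control comes from differentiating the problem in time. Here the meniscus takes the place of the solid, and the second variation of the capillary energy takes the place of the elastic energy. Extending the normal velocity of the interface lets us solve the cell problems. It also shows that the dissipation controls the displacement of the interface up to lower order terms. We then observe that the terms of size $\e^{-1}$ in the linearized problem act on the interface only through solenoidal velocities, so that they can be paired with the dissipation. This gives a stability estimate with only polynomial losses in $\e$, and an expansion of high order compensates for these.

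For one fluid, Darcy's law was proved by Tartar \cite{Tartar} and Allaire \cite{Allaire}. For two fluids the macroscopic law was obtained formally in \cite{AuriaultSP,Auriault,Whitaker}, see also \cite{Bourgeat}. The cell problem \eqref{eq:cell} below is the one found in these works. Formal derivations from phase-field models are given in \cite{DalyRoose,MetzgerKnabner}. The rigorous results known to us concern other situations: layered flow in a thin channel \cite{MikelicPaoli}, a stationary macroscopic free surface in an array of cylinders \cite{Schweizer}, and diffuse-interface models \cite{BanasMahato,RohdeWolff}. In recent work on freely evolving microstructures \cite{GPPW,EdenHoefer}, each grain is a ball and only its radius evolves. We are not aware of an earlier proof of the two-phase law from a moving capillary interface in a porous medium. Two further tools are borrowed. The Piola transformation was used for evolving pores in \cite{WiedemannPeter}. Combining an expansion of high order with a linear stability estimate is a familiar strategy for interface problems, see \cite{ABC,GuentherProkert}.

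Our result settles the derivation in the regime of stable, connected phases without contact lines. It does not cover contact lines, changes of topology, jumps between branches of equilibria, initial layers or outer boundaries.

Section \ref{sec:micro} contains the microscopic model and Section \ref{sec:main} the main results. In Section \ref{sec:fixed} we pass to a fixed domain. The Darcy law and its correctors are derived in Section \ref{sec:derivation}, and the a priori estimates in Section \ref{sec:apriori}. Section \ref{sec:existence} completes the proof. The appendices contain the Bogovskii and extension operators, the local regularity estimates, and a class of examples.

\subsection{Notations}

We write $D(v)$ for the symmetric gradient and $I$ for the unit matrix. On an interface, $n$ is the unit normal pointing from phase $1$ into phase $2$, and $\kappa=\nabla\cdot n$ is the sum of the principal curvatures. The jump $[\,\cdot\,]$ is the value in phase $1$ minus the value in phase $2$. Constants $c,C>0$ never depend on $\e$.

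\section{The microscopic model}\label{sec:micro}

\subsection{Microscopic geometry}

The macroscopic domain $\Omega$ and the reference cell $Y$ are two copies of $\R^3/\Z^3$. The pore space $Y_f\subset Y$ is a smooth domain with nonempty boundary. For $\e^{-1}\in\mathbb N$ we put
\[
\Omega_\e:=\{x\in\Omega:\ x/\e\in Y_f\},\qquad \cU:=\e^{-1}\Omega_\e\subset\R^3/\e^{-1}\Z^3 .
\]
Thus $\cU$ consists of $\e^{-3}$ cells of unit size. At time $t$, a closed surface $\Gamma_\e(t)\subset\Omega_\e$ divides $\Omega_\e$ into the two phases $\Omega^1_\e(t)$ and $\Omega^2_\e(t)$.

\subsection{Microscopic equations}

The velocity $v_\e$, the pressure $p_\e$ and the interface satisfy
\begin{subequations}\label{eq:micro}
\begin{align}
-\e^2\nabla\cdot(2\nu_iD(v_\e))+\nabla p_\e=f_i,\quad \nabla\cdot v_\e&=0 &&\text{in }\Omega^i_\e(t),\ i=1,2,\\
v_\e&=0&&\text{on }\partial\Omega_\e,\\
[v_\e]=0,\qquad [p_\e I-2\e^2\nu_iD(v_\e)]\,n&=\big(\e\gamma\kappa+g(x/\e)\big)n&&\text{on }\Gamma_\e(t),\\
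V&=v_\e\cdot n&&\text{on }\Gamma_\e(t).
\end{align}
\end{subequations}
Here $V$ is the normal velocity of the interface, $\nu_i$ are the viscosities and $\gamma$ is the surface tension. The function $g$ is the potential of the force which the wall exerts on fluid $1$, and its bulk contribution is included in $p_\e$. The standard example is the van der Waals potential $g=-a\operatorname{dist}(y,\partial Y_f)^{-3}$ near the wall, with $a>0$.

\subsection{Assumptions on the data}

\begin{enumerate}[label=(A\arabic*)]
\item $\nu_1,\nu_2,\gamma>0$, $g\in C^\infty(Y_f)$, and $f_1,f_2\in C^\infty([0,T]\times\Omega)^3$.
\item\label{A2} There are an open interval $\Lambda$, an open set $\mathcal C\subset Y_f$ and a smooth proper map $\psi$ from $\mathcal C$ onto $\Lambda$ without critical points, with the following property. Each level set $\Gamma_\lambda:=\{\psi=\lambda\}$ divides $Y_f$ into two domains $Y^1_\lambda$ and $Y^2_\lambda$, the normal $n=\nabla\psi/|\nabla\psi|$ points from $Y^1_\lambda$ into $Y^2_\lambda$, and
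\[
\gamma\kappa+g=\lambda\quad\text{on }\Gamma_\lambda .
\]
\item\label{A3} The preimages of $Y^1_\lambda$ and $Y^2_\lambda$ in $\R^3$ are connected.
\end{enumerate}

\begin{remark}\label{rem:stable}
Assumption \ref{A2} describes a strictly stable branch of equilibria. Let
\[
\mathcal J:=-\gamma(\Delta_{\Gamma_\lambda}+|\nabla n|^2)+\partial_ng
\]
be the Jacobi operator, where $|\nabla n|$ is the norm of the second fundamental form. By Lemma \ref{lem:jacobi} below, \ref{A2} implies that $\mathcal J$ is positive. Conversely, if $\mathcal J$ is positive at one equilibrium, the implicit function theorem gives a branch through it. The normal speed $\omega$ of this branch solves $\mathcal J\omega=1$ and is positive by the maximum principle, so \ref{A2} holds near this equilibrium. For $g=0$ we have $\int\mathcal J1\le0$, so a wall potential is necessary when there are no contact lines. Appendix \ref{app:example} verifies \ref{A2} and \ref{A3} for van der Waals films.
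\end{remark}

We fix a compact interval $\Lambda_0\subset\Lambda$, a value $\lambda_*\in\Lambda_0$, and a field $Z\in C_0^\infty(\mathcal C)^3$ equal to $\nabla\psi/|\nabla\psi|^2$ on $\psi^{-1}(\Lambda_0)$. Let $\Phi(s,y)$ be the flow of $Z$ with $\Phi(\lambda_*,y)=y$. We put $\Gamma:=\Gamma_{\lambda_*}$ and $Y^i:=Y^i_{\lambda_*}$, and denote their periodic repetitions in $\cU$ by $\Sigma$ and $\cU^i$. For $\lambda\in\Lambda_0$, the map $\Phi(\lambda,\cdot)$ sends $\Gamma$ to $\Gamma_\lambda$ and $Y^i$ to $Y^i_\lambda$.

\begin{definition}[Strong solution]
A strong solution of \eqref{eq:micro} is given by a height function $h_\e\in H^1((0,T),H^{5/2}(\Sigma))$ with values in the interior of $\Lambda_0$, the interface
\[
\Gamma_\e(t)=\{\e\,\Phi(h_\e(t,\sigma),\sigma):\ \sigma\in\Sigma\},
\]
and functions $v_\e(t)\in H^1_0(\Omega_\e)^3$ and $p_\e(t)$, of class $H^2$ and $H^1$ respectively in each phase, such that \eqref{eq:micro} holds almost everywhere.
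\end{definition}

We use the variables $y=x/\e$ and $\tau=t/\e^2\in I_\e:=(0,T/\e^2)$. The norm of $H^m(\cU^1)\times H^m(\cU^2)$ is denoted by $\|\cdot\|_m$. The norm of $H^s:=H^s(\Sigma)$, defined by a periodic atlas, is denoted by $|\cdot|_s$, and $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(\Sigma)$. Trace, embedding and product inequalities in these norms are sums of local ones, so their constants do not depend on $\e$. A function of $(\tau,y)$ is called $O(\e^m)$ if it and each of its derivatives, taken in each phase, are bounded by a constant times $\e^m$.

\section{Main results and the two-phase Darcy law}\label{sec:main}

For $\lambda\in\Lambda$ let $S_i(\lambda):=|Y^i_\lambda|$ and
\[
\cV_\lambda:=\{\phi\in H^1_0(Y_f)^3:\ \nabla\cdot\phi=0,\ \phi\cdot n=0\text{ on }\Gamma_\lambda\}.
\]
Given $\xi=(\xi_1,\xi_2)\in\R^3\times\R^3$, let $w_\lambda[\xi]\in\cV_\lambda$ solve
\begin{equation}\label{eq:cell}
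\sum_{i=1}^2\int_{Y^i_\lambda}2\nu_iD(w_\lambda[\xi]):D(\phi)\,dy=\sum_{i=1}^2\int_{Y^i_\lambda}\xi_i\cdot\phi\,dy\qquad\text{for all }\phi\in\cV_\lambda .
\end{equation}
The permeabilities $K_{ij}(\lambda)\in\R^{3\times3}$ are defined by $\int_{Y^i_\lambda}w_\lambda[\xi]\,dy=\sum_jK_{ij}(\lambda)\xi_j$.

\begin{theorem}\label{thm:coeff}
The functions $S_i$ and $K_{ij}$ are smooth on $\Lambda$, and $S_1'=-S_2'>0$. The $6\times6$ matrix $(K_{ij})$ is symmetric and positive definite.
\end{theorem}

The macroscopic model for the pressures $P_1,P_2$ in $(0,T)\times\Omega$ is
\begin{equation}\label{eq:macro}
\partial_tS_i(\lambda)+\nabla\cdot q_i=0,\qquad q_i=\sum_{j=1}^2K_{ij}(\lambda)(f_j-\nabla P_j),\qquad P_1-P_2=\lambda .
\end{equation}
By Theorem \ref{thm:coeff}, the saturation $s=S_1(\lambda)/|Y_f|$ can replace $\lambda$. The last equation then reads $P_2-P_1=p_c(s)$ with a decreasing capillary pressure $p_c$. The blocks $K_{12}=K_{21}^t$ describe the viscous coupling of the phases. Neglecting them gives the form of the law used in practice.

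\begin{theorem}\label{thm:main}
Let $(P_1,P_2)$ be a smooth solution of \eqref{eq:macro} on $[0,T]\times\Omega$ such that $\lambda$ takes its values in the interior of $\Lambda_0$. Put
\[
w(t,x,y):=w_{\lambda(t,x)}[f_1-\nabla P_1,f_2-\nabla P_2](y).
\]
There are smooth functions $h^1,\dots,h^{14}$ on $[0,T]\times\Omega\times\Gamma$, independent of $\e$, with the following property. For small $\e$ and initial data
\begin{equation}\label{eq:data}
h_\e(0,\sigma)=\lambda(0,\e\sigma)+\sum_{k=1}^{14}\e^kh^k(0,\e\sigma,\sigma)+O(\e^{15}),
\end{equation}
problem \eqref{eq:micro} has a strong solution on $[0,T]$. It is unique up to adding a function of time to $p_\e$. For all $t\in[0,T]$,
\begin{align}
\sup_{x\in\Gamma_\e(t)}|\psi(x/\e)-\lambda(t,x)|&\le C\e,\label{eq:err1}\\
\sup_{x\in\Omega_\e}|v_\e(t,x)-w(t,x,x/\e)|&\le C\e,\label{eq:err2}\\
\inf_{c\in\R}\sum_{i=1}^2\|p_\e(t)-P_i(t)-c\|_{L^2(\Omega^i_\e(t))}&\le C\e.\label{eq:err3}
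\end{align}
If $\lambda$ is constant and $f_1=f_2=0$ on an initial time interval, then all $h^k$ vanish at $t=0$. In this case the flow may start from the exact periodic equilibrium.
\end{theorem}

Let $\chi^i_\e$ be the indicator function of $\Omega^i_\e(t)$. By \eqref{eq:err1} and \eqref{eq:err2}, the averages of $\chi^i_\e$ and $\chi^i_\e v_\e$ over any cell of size $\e$ differ from $S_i(\lambda)$ and $q_i$ by at most $C\e$. No smallness of the forces, of the variation of $\lambda$, or of $T$ is required. The cubes of side $\e$ contain the whole microstructure, and \eqref{eq:err1} locates the interface in them up to a distance $C\e^2$.

\section{Transformation to a fixed domain}\label{sec:fixed}

We extend the height function to a function $h$ on $\cU$ with $|Z\cdot\nabla h|\le\frac12$, and put $\Theta_h(y):=\Phi(h(y),y)$. Since $\partial_s\Phi=(\partial_y\Phi)Z$, the Jacobi matrix of $\Theta_h$ is
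\begin{equation}\label{eq:F}
F=\partial_y\Phi(h,y)\,(I+Z\otimes\nabla h).
\end{equation}
So $\Theta_h$ is a local diffeomorphism of the large torus. It is homotopic to the identity, hence a diffeomorphism. It fixes a neighbourhood of the solid and maps $\Sigma$ onto $\e^{-1}\Gamma_\e$. The Piola transformation
\[
\Pio_hu:=\big(Fu/\det F\big)\circ\Theta_h^{-1}
\]
preserves solenoidality and fluxes through surfaces. We define new unknowns by $\Pio_hu=\e v_\e(t,\e\,\cdot)$ and $p=p_\e(t,\e\Theta_h)$, and set
\[
a_h(u,\phi):=\sum_i\int_{\Theta_h(\cU^i)}2\nu_iD(\Pio_hu):D(\Pio_h\phi)=\int_{\cU}\cS_hu\cdot\phi+\int_\Sigma\cT_hu\cdot\phi .
\]
The operators $\cS_h$ and $\cT_h$ arise from integration by parts in each phase. By the chain rule,
\begin{equation}\label{eq:structure}
D(\Pio_hu)\circ\Theta_h=\mathsf c_1\nabla u+(\mathsf c_2\nabla^2h+\mathsf c_3)u,
\end{equation}
where the tensors $\mathsf c_j$ are smooth functions of $(y,h,\nabla h)$ and periodic in $y$.

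Let $\mu(h)$ be the value of $\gamma\kappa+g$ on the surface $\Theta_h(\Sigma)$, pulled back to $\Sigma$. This is a quasilinear operator of second order, and it depends only on the trace of $h$. For $\sigma\in\Sigma$ let
\[
J(\sigma,s):=\det\partial_y\Phi(s,\sigma)\;Z(\sigma)\cdot n(\sigma)>0,\qquad Q(h):=\int_{\lambda_*}^{h}J(\cdot,s)\,ds .
\]
By \eqref{eq:F}, $Z(\Theta_h)\cdot(\operatorname{cof}F)n=J(\cdot,h)$. Hence \eqref{eq:micro} is equivalent to the following system for $u\in H^1_0(\cU)^3$, $p$ and $h$:
\begin{subequations}\label{eq:fixed}
\begin{align}
\cS_hu+\nabla p=\e F^tf_i(\e^2\tau,\e\Theta_h),\qquad\nabla\cdot u&=0&&\text{in }\cU^i,\label{eq:fixed_a}\\
\cT_hu-[p]n+\mu(h)n&=0&&\text{on }\Sigma,\label{eq:fixed_b}\\
\partial_\tau Q(h)&=u\cdot n&&\text{on }\Sigma.\label{eq:fixed_c}
\end{align}
\end{subequations}
The same notation is used on the cell $Y$ when $h=\lambda$ is constant.

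\begin{lemma}\label{lem:jacobi}
For constant $\lambda\in\Lambda_0$ we have $\mu(\lambda)=\lambda$ and
\[
\mu'(\lambda)\eta=\eta-J^{-1}\nabla_\Gamma\cdot(\Xi\,\nabla_\Gamma\eta),
\]
where $J=J(\sigma,\lambda)$, and $\Xi=\Xi(\sigma,\lambda)$ is smooth, symmetric and positive definite on the tangent planes.
\end{lemma}
\begin{proof}
The first claim is \ref{A2}. A variation $\eta$ of the height displaces $\Gamma_\lambda$ in the normal direction by $\omega\eta$, where $\omega=1/|\nabla\psi|$. As $\gamma\kappa+g$ is constant on $\Gamma_\lambda$, the tangential displacement does not contribute, and $\mu'(\lambda)\eta=\mathcal J(\omega\eta)$. Differentiating $\mu(\lambda)=\lambda$ gives $\mathcal J\omega=1$. Therefore
\[
\mathcal J(\omega\eta)=\eta-\gamma\omega^{-1}\nabla_{\Gamma_\lambda}\cdot(\omega^2\nabla_{\Gamma_\lambda}\eta).
\]
The pull-back of $\omega$ times the area element of $\Gamma_\lambda$ is $J$ times the area element of $\Gamma$. This gives the formula.
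\end{proof}

We next collect uniform estimates for the Stokes problem. Let $\cV:=\{u\in H^1_0(\cU)^3:\nabla\cdot u=0\}$.

\begin{lemma}\label{lem:stokes}
Let $h=O(1)$ and $|Z\cdot\nabla h|\le\frac12$. Then $c\|u\|_1^2\le a_h(u,u)\le C\|u\|_1^2$ on $H^1_0(\cU)^3$, and the following holds.
\begin{enumerate}[label=(\roman*)]
\item If $\int_\cU G_2=0$, the problem
\begin{equation}\label{eq:free}
\cS_hu+\nabla p=G_0,\qquad\cT_hu-[p]n=G_1,\qquad\nabla\cdot u=G_2
\end{equation}
has a unique solution $(u,p)\in H^1_0(\cU)^3\times L^2(\cU)/\R$. For all integers $m\ge0$,
\[
\|u\|_{m+2}+\e^3\|p\|_{L^2/\R}\le C_m\big(\|G_0\|_m+|G_1|_{m+1/2}+\e^{-3}\|G_2\|_{m+1}\big).
\]
\item For $\beta\in H^{-1/2}$ let $u_\beta\in\cV$ solve $a_h(u_\beta,\phi)=\langle\beta,\phi\cdot n\rangle$ for all $\phi\in\cV$. Then
\begin{align}
|\beta|_{-1/2}&\le C\big(\|u_\beta\|_1+|\beta|_{-1}\big),\label{eq:beta1}\\
|\beta|_{1/2}&\le C\big(|u_\beta\cdot n|_{3/2}+|\beta|_{-1/2}\big)\qquad\text{if }u_\beta\cdot n\in H^{3/2}.\label{eq:beta2}
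\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\Pio_h$ and its inverse are uniformly bounded on $H^1_0(\cU)^3$. Fields in this space satisfy $\|\nabla u\|_{L^2}^2\le2\|D(u)\|_{L^2}^2$. They vanish on the solid part of every cell, so Poincar\'e's inequality holds cell by cell. This gives the bounds on $a_h$.

For (i), we remove $G_2$ with Lemma \ref{lem:bog}(i) and apply the Lax--Milgram lemma in $\cV$. This bounds $\|u\|_1$. The pressure and its bound follow from Lemma \ref{lem:bog}(i) by duality. Summing the local estimates of Lemma \ref{lem:reg} bounds $\|u\|_{m+2}$.

For \eqref{eq:beta1}, take $\xi\in H^{1/2}$ and write $\xi=\phi\cdot n+\xi'$ as in Lemma \ref{lem:bog}(ii). Then
\[
\langle\beta,\xi\rangle=a_h(u_\beta,\phi)+\langle\beta,\xi'\rangle\le C\big(\|u_\beta\|_1+|\beta|_{-1}\big)|\xi|_{1/2}.
\]
For \eqref{eq:beta2}, note that $u_\beta$ and its pressure solve problem (C) of Lemma \ref{lem:reg}, and the only nonzero datum is $u_\beta\cdot n$. Hence
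\[
\|u_\beta\|_2+\|\nabla p\|_0\le C\big(|u_\beta\cdot n|_{3/2}+|\beta|_{-1/2}\big).
\]
We have $\beta=\cT_hu_\beta\cdot n-[p]$. So on each chart, $\beta$ is a constant plus a function whose $H^{1/2}$-norm is bounded by the local norms of $u_\beta$ and $\nabla p$. The constant is bounded by the same norms and the local $H^{-1/2}$-norm of $\beta$. We sum over the charts.
\end{proof}

\section{Derivation of the two-phase Darcy law}\label{sec:derivation}

\subsection{The cell problems}

\begin{lemma}\label{lem:cell}
Let $\lambda\in\Lambda_0$. Let $G_0,G_2$ be smooth on each $\overline{Y^i}$, let $G_1,G_3$ be smooth on $\Gamma$, and assume
\begin{equation}\label{eq:compat}
\int_{Y^1}G_2=\int_\Gamma G_3=-\int_{Y^2}G_2 .
\end{equation}
Then there are $u\in H^1_0(Y_f)^3$ and $p$, smooth on each $\overline{Y^i}$, with
\[
\cS_\lambda u+\nabla p=G_0,\quad\nabla\cdot u=G_2\ \text{ in }Y^i,\qquad u\cdot n=G_3,\quad(\cT_\lambda u-G_1)\times n=0\ \text{ on }\Gamma .
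\]
The velocity is unique, and the pressure is unique up to one constant in each phase. If $p$ has mean zero in each phase, the solution depends smoothly on $\lambda$ and on the data.
\end{lemma}
\begin{proof}
Extend $G_3n$ to a field in $H^1_0(Y_f)^3$. By \eqref{eq:compat}, the Bogovskii operators of $Y^1$ and $Y^2$ correct its divergence to $G_2$ without changing its trace on $\Gamma$. The difference between $u$ and this extension must lie in $\cV_{\lambda_*}$, where it is determined by the Lax--Milgram lemma.

If $\phi\in H^1_0(Y_f)^3$ and $\phi\cdot n=0$ on $\Gamma$, then $\nabla\cdot\phi$ has mean zero in each phase, and every such divergence occurs. The closed range theorem therefore gives the pressure, up to two constants. Smoothness follows from Lemma \ref{lem:reg}. The problem is thus an isomorphism between fixed Sobolev spaces, and it depends smoothly on $\lambda$. So does its inverse.
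\end{proof}

The function $\Phi(\lambda,y)-y$ is periodic. Integration by parts therefore gives, for $\phi\in\cV_{\lambda_*}$,
\begin{equation}\label{eq:mean}
\int_{Y^i_\lambda}\Pio_\lambda\phi=\int_{Y^i}(\partial_y\Phi)\,\phi=\int_{Y^i}\phi .
\end{equation}
Consequently, $W_\lambda[\xi]:=\Pio_\lambda^{-1}w_\lambda[\xi]$ is the velocity of Lemma \ref{lem:cell} for $G_1=G_2=G_3=0$, and for either of the forces $G_0=\xi_i$ and $G_0=(\partial_y\Phi)^t\xi_i$ in $Y^i$. Moreover, $\int_{Y^i}W_\lambda[\xi]=\sum_jK_{ij}\xi_j$.

\begin{proof}[Proof of Theorem \ref{thm:coeff}]
Since $\Lambda_0$ is arbitrary, smoothness follows from Lemma \ref{lem:cell}. We have $S_1'(\lambda)=\int_\Gamma J(\cdot,\lambda)>0$ and $S_1+S_2=|Y_f|$. Testing \eqref{eq:cell} with $w_\lambda[\xi']$ gives
\[
\sum_{i,j}\xi_i\cdot K_{ij}\xi_j'=\sum_i\int_{Y^i_\lambda}2\nu_iD(w_\lambda[\xi]):D(w_\lambda[\xi']),
\]
so the matrix is symmetric and nonnegative. If $w_\lambda[\xi]=0$, then $\xi_i$ annihilates all solenoidal fields in $H^1_0(Y^i_\lambda)^3$. Hence $\xi_i=\nabla\pi_i$ with $\pi_i$ periodic. By \ref{A3}, $\xi_i\cdot y-\pi_i$ is constant on the preimage of $Y^i_\lambda$. This forces $\xi_i=0$.
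\end{proof}

\subsection{The Darcy law and the correctors}

From now on $(P_1,P_2)$ and $\lambda$ are as in Theorem \ref{thm:main}. Functions of $(t,x,y)$ are regarded as functions of $(\tau,y)$ through $t=\e^2\tau$ and $x=\e y$.

\begin{proposition}\label{prop:approx}
Let $u^1:=W_\lambda[f_1-\nabla P_1,f_2-\nabla P_2]$. There are functions $h^k$ as in Theorem \ref{thm:main} with the following property. For all data \eqref{eq:data} there is a function $\bar h$ on $I_\e\times\cU$, with $\bar h(0)=h_\e(0)$ on $\Sigma$, such that the solution $(\bar u,\bar p)$ of \eqref{eq:fixed_a}--\eqref{eq:fixed_b} for $h=\bar h$ satisfies
\begin{gather}
\bar h-\lambda=O(\e),\qquad\partial_\tau\bar h=O(\e^2),\qquad\bar u-\e u^1=O(\e^2),\qquad\partial_\tau\bar u=O(\e^3),\label{eq:approx}\\
r:=\bar u\cdot n-\partial_\tau Q(\bar h)=O(\e^{10}),\qquad\inf_{c}\sum_i\|\bar p-P_i-c\|_{L^2(\cU^i)}\le C\e^{-1/2}.\label{eq:residual}
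\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: the hierarchy.} We insert
\[
h=\lambda+\sum_{k\ge1}\e^kh^k,\qquad u=\sum_{k\ge1}\e^ku^k,\qquad p=P_i+\sum_{k\ge1}\e^kp^k
\]
into \eqref{eq:fixed}, with coefficients depending on $(t,x,y)$ and $u^k\in H^1_0(Y_f)^3$. Each $h^k$ is extended from $\Gamma$ to $Y_f$ by a fixed linear extension operator which preserves smoothness. We replace $\nabla$ by $\nabla_y+\e\nabla_x$, $\partial_\tau$ by $\e^2\partial_t$, and $\e\Theta_h$ by $x+\e(\Phi(h,y)-y)$, and expand in powers of $\e$.

Let $Q^k$ be the coefficient of $\e^k$ in $Q(h)$, and put $Q^{-1}=0$, $u^0=0$ and $p^0=P_i$ in $Y^i$. The equations of order zero hold because $[p^0]=\lambda=\mu(\lambda)$. The equations of order $k\ge1$ are
\begin{subequations}\label{eq:order}
\begin{align}
\cS_\lambda u^k+\nabla_yp^k=R_0^k-\nabla_xp^{k-1},\qquad\nabla_y\cdot u^k&=-\nabla_x\cdot u^{k-1},\\
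u^k\cdot n&=\partial_tQ^{k-2},\\
\cT_\lambda u^k-R_1^k&=\big([p^k]-\mu'(\lambda)h^k-R_2^k\big)n .\label{eq:order_c}
\end{align}
\end{subequations}
Here $R_0^k$ and $R_1^k$ collect the remaining viscous and force terms, and $R_2^k$ collects the remaining terms of $\mu(h)$. They depend only on $\lambda$ and on $h^j,u^j$ with $j<k$. We have $R_0^1=(\partial_y\Phi)^tf_i$ and $R_1^1=0$.

Both $u$ and the force carry a factor $\e$. Hence, for $k\ge1$, the terms $R_0^{k+1}$ and $R_1^{k+1}$ are affine in $h^k$ and contain no $x$-derivative of it. Also, $Q^k-J(\cdot,\lambda)h^k$ depends only on $\lambda$ and on $h^j$ with $j<k$.

If we disregard the normal component of \eqref{eq:order_c}, then \eqref{eq:order} is a problem for $(u^k,p^k)$ of the type treated in Lemma \ref{lem:cell}. We call it the reduced problem. It involves neither $h^k$ nor $R_2^k$. For the reduced problem of order $k+1$, condition \eqref{eq:compat} reads
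\begin{equation}\label{eq:solv}
\partial_t\int_\Gamma Q^{k-1}+\nabla_x\cdot\int_{Y^1}u^k=0,\qquad\nabla_x\cdot\int_{Y_f}u^k=0 .
\end{equation}
The reduced problem of order $1$ is solved by the field $u^1$ in the statement. Since $\int_\Gamma Q^0=S_1(\lambda)-S_1(\lambda_*)$, condition \eqref{eq:solv} for $k=1$ is exactly the Darcy law \eqref{eq:macro}.

\emph{Step 2: induction.} Let $k\ge1$. Suppose that all equations of order less than $k$, the reduced problem of order $k$, and \eqref{eq:solv} are satisfied. Then $p^k=\tilde p^k+P_i^k(t,x)$ in $Y^i$, where $\tilde p^k$ is known and $P_1^k,P_2^k$ are free. Put $\theta:=P_1^k-P_2^k$. By Lemma \ref{lem:jacobi}, $\mu'(\lambda)$ is invertible on $C^\infty(\Gamma)$ and $\mu'(\lambda)1=1$. So the normal component of \eqref{eq:order_c} gives $h^k=\tilde h^k+\theta$ on $\Gamma$, with $\tilde h^k$ known.

By \eqref{eq:solv}, the reduced problem of order $k+1$ is solvable. By the structure of $R_0^{k+1}$ and $R_1^{k+1}$, its solution has the form
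\[
u^{k+1}=\tilde u^{k+1}-W_\lambda[\nabla P_1^k,\nabla P_2^k]+\theta\,u^*
\]
with known smooth fields $\tilde u^{k+1}$ and $u^*$. Condition \eqref{eq:solv} with $k+1$ in place of $k$ thus becomes
\begin{equation}\label{eq:linmacro}
\partial_t(S_1'(\lambda)\theta)+\nabla\cdot j_1=\varphi_1,\qquad\nabla\cdot(j_1+j_2)=\nabla\cdot\varphi_2,\qquad j_i=\theta b_i-\sum_lK_{il}\nabla P_l^k,
\end{equation}
with known smooth $\varphi_1,\varphi_2,b_1,b_2$.

After the substitution $P_1^k=P_2^k+\theta$, the second equation is elliptic for $P_2^k$, with tensor $\sum_{i,l}K_{il}>0$. It determines $P_2^k$, with mean zero, in terms of $\theta$. Test the first equation with $\theta$ and the second with $P_2^k$, and add. The principal part is
\[
\sum_{i,l}\int_\Omega\nabla P_i^k\cdot K_{il}\nabla P_l^k\ge c\big(\|\nabla\theta\|_{L^2}^2+\|\nabla P_2^k\|_{L^2}^2\big).
\]
Hence the equation for $\theta$ is linear parabolic and has a unique solution with $\theta(0)=0$. The same estimate for the $x$-derivatives, followed by the equations for the $t$-derivatives, shows that this solution is smooth. This closes the induction.

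If $\lambda$ is constant and $f_i=0$ on $[0,t_0]$, then \eqref{eq:macro} gives $\nabla P_i=0$ there. By induction, all data above and all $h^k,u^k,p^k$ vanish on $[0,t_0]$.

\emph{Step 3: truncation.} We truncate the three series after $k=14$. To the series for $h$ we add a time-independent extension of the $O(\e^{15})$ term in \eqref{eq:data}. Call the results $\bar h$, $u^{\rm app}$ and $p^{\rm app}$. Then $\nabla\bar h=O(\e)$, and by Taylor's formula \eqref{eq:fixed} holds up to defects $O(\e^{15})$. The Sobolev norms of these defects are at most $C\e^{15-3/2}$.

The pair $(\bar u-u^{\rm app},\bar p-p^{\rm app})$ solves \eqref{eq:free} with the defects as data. Lemma \ref{lem:stokes}(i), applied to this problem and successively to its $\tau$-derivatives, gives
\[
\|\partial_\tau^l(\bar u-u^{\rm app})\|_m\le C_{l,m}\,\e^{21/2},\qquad\|\bar p-p^{\rm app}\|_{L^2/\R}\le C\e^{15/2}.
\]
By Sobolev's embedding, $\bar u-u^{\rm app}=O(\e^{10})$. Together with $p^{\rm app}-P_i=O(\e)$, this proves \eqref{eq:approx} and \eqref{eq:residual}.
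\end{proof}

\section{A priori estimates for the deviation}\label{sec:apriori}

We measure the deviation from $\bar h$ by the displaced volume $\zeta:=Q(h)-Q(\bar h)$ on $\Sigma$. Conversely, for $|\zeta|_{5/2}$ small, define $\eta$ pointwise by $Q(\bar h+\eta)=Q(\bar h)+\zeta$, and put $h:=\bar h+E\eta$. Here $E$ is the extension operator of Lemma \ref{lem:bog}(iii). Let $u(\tau,\zeta)$ be the solution of \eqref{eq:fixed_a}--\eqref{eq:fixed_b} for this $h$. The remaining equation \eqref{eq:fixed_c} becomes
\begin{equation}\label{eq:evol}
\partial_\tau\zeta=\cF(\tau,\zeta):=u(\tau,\zeta)\cdot n-\partial_\tau Q(\bar h),\qquad\zeta(0)=0,
\end{equation}
and $\cF(\tau,0)=r$. We write $\cV^2:=\{u\in\cV:\|u\|_2<\infty\}$.

\begin{lemma}\label{lem:smooth}
There is $\delta>0$, independent of $\e$, such that $(\tau,\zeta)\mapsto u(\tau,\zeta)\in\cV^2$ is well defined and smooth for $|\zeta|_{5/2}<\delta$. This map and each of its derivatives are bounded by a constant times $\e^{-3/2}$. The same holds for $\cF$ with values in $H^{3/2}$.
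\end{lemma}
\begin{proof}
The spaces $H^{3/2}(\Sigma)$, $H^{5/2}(\Sigma)$ and $H^2(\cU)$ are algebras, and composition with smooth functions acts smoothly on them. So $\zeta\mapsto h-\bar h$ is smooth with values in $H^3(\cU)\subset C^1(\overline{\cU})$. We use \eqref{eq:structure} and the product rules
\[
H^2\cdot H^1\subset H^1,\quad H^1\cdot H^1\subset L^2\quad\text{in }\cU^i,\qquad H^{3/2}\cdot H^{1/2}\subset H^{1/2}\quad\text{on }\Sigma .
\]
They show that $(\cS_h-\cS_{\bar h},\cT_h-\cT_{\bar h})$ is a bounded operator from $\cV^2$ to $L^2\times H^{1/2}$. It depends smoothly on $(\tau,\zeta)$, has uniformly bounded derivatives, and vanishes at $\zeta=0$.

By Lemma \ref{lem:stokes}(i) with $G_2=0$, the solution operator $L^2\times H^{1/2}\to\cV^2$ for $\bar h$ is uniformly bounded, and so are its $\tau$-derivatives. A Neumann series gives the same for $h$, including the derivatives in $\zeta$.

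Finally, the force and $\mu(h)n$ are smooth functions of $(\tau,\zeta)$ with values in $L^2\times H^{1/2}$. Their norms, and those of their derivatives, are at most $C\e^{-3/2}$, because $\cU$ has $\e^{-3}$ cells.
\end{proof}

We now identify the linearization. With $J$ and $\Xi$ evaluated at $(\sigma,\lambda(\e^2\tau,\e\sigma))$, define
\[
\cL\zeta:=J^{-1}\zeta-J^{-1}\nabla_\Sigma\cdot\big(\Xi\,\nabla_\Sigma(J^{-1}\zeta)\big).
\]
This operator is symmetric, and $\cE(\zeta):=\langle\cL\zeta,\zeta\rangle$ is uniformly equivalent to $|\zeta|_1^2$. By local elliptic regularity and interpolation, $\cL:H^{s+1}\to H^{s-1}$ is an isomorphism with uniform bounds for each $s\ge0$. The coefficients of $\partial_\tau\cL$ are $O(\e^2)$.

With $u_\beta$ as in Lemma \ref{lem:stokes}(ii) for $h=\bar h$, we put
\[
\cM\beta:=u_\beta\cdot n,\qquad A:=\cM\cL,\qquad\cD(\zeta):=\langle A\zeta,\cL\zeta\rangle=a_{\bar h}(u_{\cL\zeta},u_{\cL\zeta}).
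\]
Thus $\cE$ is the linearized capillary energy and $\cD$ is the viscous dissipation.

\begin{lemma}\label{lem:linear}
We have $\partial_\zeta\cF(\tau,0)=-A-\e B$, and the following holds with uniform constants.
\begin{enumerate}[label=(\alph*)]
\item The operators $A$, $B$, $\e^{-2}\partial_\tau A$ and $\e^{-1}\partial_\tau B$ are bounded from $H^{3/2}$ to $H^{1/2}$ and from $H^{5/2}$ to $H^{3/2}$.
\item $|\zeta|_{3/2}^2\le C(\cD(\zeta)+\cE(\zeta))$.
\item $|\langle B\zeta,\cL\zeta\rangle|\le C|\zeta|_{3/2}\,\cD(\zeta)^{1/2}$.
\item $1+A$ is an isomorphism from $H^{3/2}$ to $H^{1/2}$ and from $H^{5/2}$ to $H^{3/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\e\ell_h(\phi)$ be the integral of the force in \eqref{eq:fixed_a} against $\phi$. Then
\[
a_h(u,\phi)+\langle\mu(h),\phi\cdot n\rangle=\e\ell_h(\phi)\qquad\text{for all }\phi\in\cV .
\]
We differentiate at $\zeta=0$ in the direction $\zeta$, which corresponds to $\eta=\zeta/J(\cdot,\bar h)$. The derivative of $u$ is $-u_{\cL\zeta}-\e u'$, where $u'\in\cV$ solves
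\begin{equation}\label{eq:uprime}
\e\,a_{\bar h}(u',\phi)=\langle\mu'(\bar h)\eta-\cL\zeta,\phi\cdot n\rangle+a'_{\bar h}[E\eta](\bar u,\phi)-\e\ell'_{\bar h}[E\eta](\phi).
\end{equation}
On the right-hand side, primes denote derivatives with respect to $h$. We set $B\zeta:=u'\cdot n$.

Every term on the right of \eqref{eq:uprime} contains a factor $\e$. Indeed, $(\bar h,\nabla\bar h,\nabla^2\bar h)=(\lambda,0,0)+O(\e)$. So by Lemma \ref{lem:jacobi}, $\zeta\mapsto\mu'(\bar h)\eta-\cL\zeta$ is a differential operator of second order with coefficients $O(\e)$. In the second term, $\bar u=O(\e)$, and by \eqref{eq:structure} at most two derivatives fall on $E\eta$. Since $\|E\eta\|_2\le C|\zeta|_{3/2}$ and $\|E\eta\|_3\le C|\zeta|_{5/2}$, Lemma \ref{lem:stokes} gives
\[
\|u'\|_1\le C|\zeta|_{3/2},\qquad\|u'\|_2\le C|\zeta|_{5/2}.
\]
The same bounds hold for $u_{\cL\zeta}$. By \eqref{eq:approx}, the $\tau$-derivatives of all coefficients in $a_{\bar h}$, in $\cL$ and on the right of \eqref{eq:uprime} are $O(\e^2)$. This proves (a).

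Statement (b) is \eqref{eq:beta1} for $\beta=\cL\zeta$. For (c) we use that $u'$ is solenoidal and hence an admissible test function for $u_{\cL\zeta}$:
\[
|\langle B\zeta,\cL\zeta\rangle|=|a_{\bar h}(u_{\cL\zeta},u')|\le C\,\cD(\zeta)^{1/2}|\zeta|_{3/2}.
\]
By (b), the form $\langle(1+A)\zeta,\cL\zeta'\rangle$ is coercive on $H^{3/2}$. As $\cL$ maps $H^{3/2}$ onto $H^{-1/2}$, the Lax--Milgram lemma gives the first isomorphism in (d). If $(1+A)\zeta=G\in H^{3/2}$, then $u_{\cL\zeta}\cdot n=G-\zeta\in H^{3/2}$. By \eqref{eq:beta2}, $|\cL\zeta|_{1/2}\le C|G|_{3/2}$. This gives the second isomorphism.
\end{proof}

The next estimate holds on the whole interval $I_\e$, whose length is $T\e^{-2}$, and has no exponential loss.

\begin{proposition}\label{prop:stab}
Let $\e$ be small and $I'=(0,\tau_1)\subset I_\e$. For $G\in H^1(I',H^{3/2})$ with $G(0)\in H^{5/2}$, the problem
\begin{equation}\label{eq:lin}
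\partial_\tau\zeta+A\zeta+\e B\zeta=G,\qquad\zeta(0)=0
\end{equation}
has a unique solution in $H^1(I',H^{5/2})$, and
\[
\|\zeta\|_{H^1(I',H^{5/2})}\le C\e^{-2}\big(\|G\|_{H^1(I',H^{3/2})}+|G(0)|_{5/2}\big).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the energy estimate.} Let $\zeta\in L^2(I',H^{3/2})\cap H^1(I',H^{1/2})$ solve \eqref{eq:lin}. We test with $\cL\zeta$ and use (c):
\[
\tfrac12\tfrac{d}{d\tau}\cE+\cD\le C\e^2\cE+C\e|\zeta|_{3/2}\cD^{1/2}+C|G|_{1/2}|\zeta|_{3/2}.
\]
By Young's inequality, the last two terms are bounded by $\frac14\cD+C\e^2|\zeta|_{3/2}^2+C\e^{-2}|G|_{1/2}^2$. With (b) and small $\e$ we obtain
\[
\tfrac{d}{d\tau}\cE+\cD\le C\e^2\cE+C\e^{-2}|G|_{1/2}^2 .
\]
Since $\e^2\tau_1\le T$, Gronwall's lemma gives $\sup\cE+\int\cD\le C\e^{-2}\|G\|_{L^2(I',H^{1/2})}^2$. Using (b) once more,
\begin{equation}\label{eq:low}
\|\zeta\|_{L^2(I',H^{3/2})}\le C\e^{-2}\|G\|_{L^2(I',H^{1/2})}.
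\end{equation}
In particular, solutions are unique.

\emph{Step 2: one more derivative in space.} Let $G\in L^2(I',H^{3/2})$. For $z:=(1+A)\zeta$, problem \eqref{eq:lin} is equivalent to
\begin{equation}\label{eq:z}
\partial_\tau z+Az+\e B_1z=(1+A)G,\qquad z(0)=0,
\end{equation}
where $B_1:=\big((1+A)B-\e^{-1}\partial_\tau A\big)(1+A)^{-1}$. By (a) and (d), $B_1:H^{3/2}\to H^{1/2}$ is uniformly bounded. By (b), for small $\e$ the form $\langle(1+A+\e B_1)z,\cL z\rangle$ is uniformly coercive on $H^{3/2}$. Galerkin's method in the scalar product $\langle\cdot,\cL\,\cdot\rangle$ therefore gives a solution $z\in L^2(I',H^{3/2})\cap H^1(I',H^{1/2})$. Then $\zeta=(1+A)^{-1}z$ solves \eqref{eq:lin}.

Add $z$ to both sides of \eqref{eq:z} and test with $\cL z$. This yields
\[
\tfrac{d}{d\tau}\cE(z)+c|z|_{3/2}^2\le C\big(|G|_{3/2}^2+|z|_{1/2}^2\big).
\]
Since $|z|_{1/2}\le C|\zeta|_{3/2}$, the last term is controlled by \eqref{eq:low}. By (d),
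\begin{equation}\label{eq:high}
\|\zeta\|_{L^2(I',H^{5/2})}\le C\e^{-2}\|G\|_{L^2(I',H^{3/2})}.
\end{equation}

\emph{Step 3: differentiation in time.} Suppose first that $G(0)=0$. Extend $G$ and $\zeta$ by zero to $\tau<0$, and apply \eqref{eq:high} to backward difference quotients. In the limit, $\partial_\tau\zeta$ obeys \eqref{eq:high} with the right-hand side $\partial_\tau G-\partial_\tau(A+\e B)\,\zeta$. By (a) and \eqref{eq:high}, the second term is bounded in $L^2(I',H^{3/2})$ by $C\|G\|_{L^2(I',H^{3/2})}$. This proves the estimate. The general case reduces to this one by subtracting $\tau e^{-\tau}G(0)$ from $\zeta$.
\end{proof}

\section{Existence, uniqueness and error estimates}\label{sec:existence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X:=\{\zeta\in H^1(I_\e,H^{5/2}):\zeta(0)=0\}$. On this space, $\sup_\tau|\zeta|_{5/2}\le\|\zeta\|_X$. We write \eqref{eq:evol} as
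\begin{equation}\label{eq:fp}
\partial_\tau\zeta+A\zeta+\e B\zeta=r+\cN(\tau,\zeta).
\end{equation}
Both $\cN$ and its partial derivative in $\tau$ vanish to second order at $\zeta=0$. Lemma \ref{lem:smooth} and the chain rule therefore give, for $\|\zeta\|_X,\|\zeta'\|_X<\delta$,
\[
\|\cN(\cdot,\zeta)-\cN(\cdot,\zeta')\|_{H^1(I_\e,H^{3/2})}\le C\e^{-3/2}\big(\|\zeta\|_X+\|\zeta'\|_X\big)\|\zeta-\zeta'\|_X .
\]
Moreover, $\cN(0,\zeta(0))=0$. The set $I_\e\times\Sigma$ has measure at most $C\e^{-5}$, so \eqref{eq:residual} implies
\[
\|r\|_{H^1(I_\e,H^{3/2})}+|r(0)|_{5/2}\le C\e^{15/2}.
\]
Consider the map which sends $\zeta$ to the solution of \eqref{eq:lin} with $G=r+\cN(\cdot,\zeta)$. By Proposition \ref{prop:stab}, it sends the ball $\|\zeta\|_X\le\e^5$ into the ball of radius $C\e^{11/2}$, and its Lipschitz constant there is at most $C\e^{3/2}$. For small $\e$ it has a unique fixed point in this ball, and
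\begin{equation}\label{eq:zeta}
\|\zeta\|_X\le C\e^{11/2}.
\end{equation}
The corresponding $h=\bar h+E\eta$ takes values in the interior of $\Lambda_0$ on $\Sigma$. Undoing the transformation gives a strong solution of \eqref{eq:micro}.

Any other strong solution with the same data defines a function $\zeta'\in X$. The norm of $\zeta'$ on $(0,\tau_1)$ is continuous in $\tau_1$ and tends to zero with $\tau_1$. As long as this norm is at most $\e^5$, the function $\zeta'$ solves \eqref{eq:fp}, because the Stokes problem for a given interface has only one solution. The contraction estimate on $(0,\tau_1)$ then gives $\zeta'=\zeta$. By \eqref{eq:zeta}, the value $\e^5$ is never reached. This proves uniqueness.

It remains to prove the error estimates. By \eqref{eq:zeta} and Lemma \ref{lem:smooth}, for all $\tau$,
\[
\|h-\bar h\|_{C^1(\overline{\cU})}\le C\e^5,\qquad\|u-\bar u\|_{L^\infty(\cU)}\le C\|u-\bar u\|_2\le C\e^{7/2}.
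\]
At the point $x=\e\Phi(h(\sigma),\sigma)$ of the interface we have $\psi(x/\e)=h(\sigma)$ and $|x-\e\sigma|\le C\e$. With \eqref{eq:approx} this gives \eqref{eq:err1}.

Next, $\Theta_h$ and $F$ differ from $\Phi(\lambda,y)$ and $\partial_y\Phi(\lambda,y)$ by at most $C\e$, and $|\e^{-1}u-u^1|\le C\e$. Since $w=\Pio_\lambda u^1$, it follows that
\[
\big|v_\e(t,\e\Theta_h(y))-w\big(t,\e y,\Phi(\lambda(t,\e y),y)\big)\big|\le C\e .
\]
The function $w$ is Lipschitz continuous in $(x,y)$, because $u^1$ is continuous and smooth in each phase. This gives \eqref{eq:err2}.

Finally, $(u-\bar u,p-\bar p)$ solves \eqref{eq:free} for $\bar h$ with $G_2=0$. By the proof of Lemma \ref{lem:smooth}, the data have norm at most $C\e^{7/2}$. So $\|p-\bar p\|_{L^2/\R}\le C\e^{1/2}$ by Lemma \ref{lem:stokes}(i). We combine this with \eqref{eq:residual} and return to the variable $x$, which multiplies $L^2$-norms by at most $C\e^{3/2}$. This gives \eqref{eq:err3}. The last assertion of the theorem was shown in Step 2 of the proof of Proposition \ref{prop:approx}.
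\end{proof}

\appendix

\section{Bogovskii and extension operators}

We use Bogovskii's theorem \cite[Section III.3]{Galdi}. On a bounded Lipschitz domain, every $G\in L^2$ with mean zero is the divergence of a field in $H^1_0$, which depends linearly and boundedly on $G$. The power of $\e$ in (i) below is not optimal, but it is sufficient here.

\begin{lemma}\label{lem:bog}\
\begin{enumerate}[label=(\roman*)]
\item For $G\in L^2(\cU)$ with mean zero there is $\phi\in H^1_0(\cU)^3$ with $\nabla\cdot\phi=G$ and $\|\phi\|_1\le C\e^{-3}\|G\|_0$.
\item Every $\xi\in H^{1/2}$ can be written as $\xi=\phi\cdot n+\xi'$ with $\phi\in\cV$ and $\|\phi\|_1+|\xi'|_1\le C|\xi|_{1/2}$.
\item There is a linear right inverse $E$ of the trace on $\Sigma$ which is uniformly bounded from $H^s(\Sigma)$ to $H^{s+1/2}(\cU)$ for $s=\frac32,\frac52$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $\overline{Y_f}$ by finitely many small balls whose intersections with $Y_f$ are Lipschitz domains. We may assume that each ball which meets $\Gamma$ lies in $Y_f$ and is cut by $\Gamma$ into two Lipschitz domains. Periodic repetition gives at most $C\e^{-3}$ balls $O_j$ with bounded overlap, and a periodic partition of unity $\chi_j$.

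(i) By \ref{A3}, the intersection graph of the sets $O_j\cap\cU$ is connected. Choose a spanning tree and, for each edge, a fixed bump function of integral one in the corresponding overlap. Starting from the leaves, transfer the integrals $\int\chi_jG$ along the tree by means of these bumps. We obtain $G=\sum_jG_j$, where $G_j$ is supported in $O_j\cap\cU$ and has mean zero. Every transferred amount is at most $\|G\|_{L^1}\le C\e^{-3/2}\|G\|_0$. Hence $\sum_j\|G_j\|_0^2\le C\e^{-6}\|G\|_0^2$. Apply Bogovskii's theorem to each $G_j$ and sum.

(ii) For each ball meeting $\Sigma$, take $b_j\in C_0^\infty(O_j\cap\Sigma)$ with integral one, and put $\xi_j:=\chi_j\xi-b_j\int_\Sigma\chi_j\xi$. Extend $\xi_jn$ to a field in $H^1_0(O_j)^3$. As $\int_\Sigma\xi_j=0$, its divergence has mean zero on either side of $\Sigma$. So the divergence can be removed on each side without changing the trace. Let $\phi$ be the sum of the resulting fields, and let $\xi':=\sum_jb_j\int_\Sigma\chi_j\xi$.

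(iii) Apply the standard right inverse of the trace to each $\chi_j\eta$ in a chart, cut off, and sum.
\end{proof}

\section{Local regularity}

We use the following classical estimates; see \cite{ADN} for elliptic systems, \cite{PruessSimonett} for two-phase Stokes problems, and \cite{SolonnikovScadilov} for the slip condition.

\begin{lemma}\label{lem:reg}
Let $h$ be as in Lemma \ref{lem:stokes}, and let $O\Subset O'$ be small concentric balls. Let $(u,p)\in H^1\times L^2$, with $u=0$ on $\partial\cU$, be a weak solution in $O'\cap\cU$ of one of the following problems:
\begin{enumerate}
\item[(F)] problem \eqref{eq:free};
\item[(C)] problem \eqref{eq:free} with the normal component of the interface condition replaced by $u\cdot n=G_3$.
\end{enumerate}
Then for every integer $m\ge0$,
\[
\|u\|_{m+2}+\|\nabla p\|_m\le C_m\big(\|u\|_1+\|G_0\|_m+|G_1|_{m+1/2}+\|G_2\|_{m+1}+|G_3|_{m+3/2}\big).
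\]
The norms are taken over $O$ on the left and over $O'$ on the right, and the last term is absent for (F).
\end{lemma}
\begin{proof}
We recall the argument near $\Sigma$, to explain why the pressure does not appear on the right. Flatten $\Sigma$ with a Piola transformation, which preserves the form of the divergence and of the constraint. In case (C), subtract an extension of $G_3n$.

The weak formulation is unchanged if we subtract one constant from $p$ in case (F), or one constant on each side in case (C). After this, Bogovskii's theorem on the ball, respectively on the two half-balls, bounds $p$ in $L^2$ by the right-hand side. The test spaces are invariant under tangential translations, and $a_h$ is coercive on fields with compact support. Tangential difference quotients therefore bound the tangential derivatives of $\nabla u$ and $p$. The normal derivatives follow from the Stokes equations on each side. Away from $\Sigma$, the statement is the usual interior or Dirichlet estimate.
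\end{proof}

\section{Wetting films}\label{app:example}

Suppose that the preimages of $Y_f$ and of $\partial Y_f$ in $\R^3$ are connected. An example is $Y_f=\{\sum_j\cos2\pi y_j>0\}$. Let $d$ be the distance to the wall, and let $\{0<d<d_0\}$ be a tubular neighbourhood.

\begin{lemma}
Let $g=\Pi(d)$ for $0<d<d_0$, where $\Pi$ is smooth and $\Pi'>0$, for instance $\Pi(d)=-ad^{-3}$. Let $\Lambda$ be an open interval whose closure is a compact subset of $\Pi((0,d_0))$. Then \ref{A2} and \ref{A3} hold for all sufficiently small $\gamma>0$.
\end{lemma}
\begin{proof}
In this proof, constants are independent of $\gamma$. We look for $\Gamma_\lambda$ as the normal graph of a function $\rho$ over $\partial Y_f$. Its curvature is
\[
\kappa=-\mathsf a(y,\rho,\nabla\rho):\nabla^2\rho+\mathsf b(y,\rho,\nabla\rho),\qquad\mathsf a>0 .
\]
Put $\rho_0:=\Pi^{-1}(\lambda)$, $\rho=\rho_0+\eta$ and $\mathcal K\eta:=\Pi'(\rho_0)\eta-\gamma\,\mathsf a(y,\rho_0,0):\nabla^2\eta$. For small $\gamma$, the elliptic resolvent estimate shows that $\mathcal K$ is invertible, with
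\[
\|\eta\|_*:=\|\eta\|_{H^3}+\gamma^{1/2}\|\eta\|_{H^4}+\gamma\|\eta\|_{H^5}\le C\|\mathcal K\eta\|_{H^3}.
\]
The equation $\gamma\kappa+\Pi(\rho)=\lambda$ takes the form $\mathcal K\eta=\mathcal R(\eta)$, with $\|\mathcal R(0)\|_{H^3}\le C\gamma$. Since $H^3$ is an algebra, on the ball $\|\eta\|_*\le M\gamma$ we have $\|\mathcal R'(\eta)\eta'\|_{H^3}\le C_M\gamma^{1/2}\|\eta'\|_*$. The contraction principle gives a solution. It is smooth in $(y,\lambda)$ by elliptic regularity and the implicit function theorem.

Differentiation in $\lambda$ gives $(\mathcal K-\mathcal R'(\eta))\partial_\lambda\rho=1$. As $\mathcal K(1/\Pi'(\rho_0))=1$, we obtain $\|\partial_\lambda\rho-1/\Pi'(\rho_0)\|_{H^3}\le C\gamma^{1/2}$. Thus $\partial_\lambda\rho>0$, and the graphs foliate an open set $\mathcal C$. This defines $\psi$. The preimage of the film $Y^1_\lambda$ is diffeomorphic to the product of the periodic wall with an interval, and the preimage of $Y^2_\lambda$ is diffeomorphic to the periodic pore space. Both are connected.
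\end{proof}

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.} 17, 1964.
\bibitem{ABC} N. D. Alikakos, P. W. Bates, X. Chen. Convergence of the Cahn--Hilliard equation to the Hele-Shaw model. \emph{Arch. Rational Mech. Anal.} 128, 1994.
\bibitem{Allaire} G. Allaire. Homogenization of the Stokes flow in a connected porous medium. \emph{Asymptotic Anal.} 2, 1989.
\bibitem{Auriault} J.-L. Auriault. Nonsaturated deformable porous media: quasistatics. \emph{Transp. Porous Media} 2, 1987.
\bibitem{AuriaultSP} J.-L. Auriault, E. Sanchez-Palencia. Remarques sur la loi de Darcy pour les \'ecoulements biphasiques en milieu poreux. \emph{J. M\'ec. Th\'eor. Appl.}, special issue, 1986.
\bibitem{BanasMahato} L. Ba\v{n}as, H. S. Mahato. Homogenization of evolutionary Stokes--Cahn--Hilliard equations for two-phase porous media flow. \emph{Asymptot. Anal.} 105, 2017.
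\bibitem{Bourgeat} A. Bourgeat. Two-phase flow. In U. Hornung, editor, \emph{Homogenization and Porous Media}. Springer, 1997.
\bibitem{DalyRoose} K. R. Daly, T. Roose. Homogenization of two fluid flow in porous media. \emph{Proc. R. Soc. A} 471, 2015.
\bibitem{EdenHoefer} M. Eden, R. M. H\"ofer. Reactive flow around spherically evolving particles in critical and supercritical dilute regimes. arXiv:2608.28489, 2026.
\bibitem{Gahn} M. Gahn. Derivation of a Biot-Plate-System for a thin poroelastic layer. arXiv:2403.04392, 2024.
\bibitem{GPPW} M. Gahn, M. A. Peter, I. S. Pop, D. Wiedemann. Rigorous derivation of an effective model for coupled Stokes advection, reaction and diffusion with freely evolving microstructure. Preprint, 2024.
\bibitem{Galdi} G. P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Second edition, Springer, 2011.
\bibitem{GuentherProkert} M. G\"unther, G. Prokert. A justification for the thin film approximation of Stokes flow with surface tension. \emph{J. Differential Equations} 245, 2008.
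\bibitem{Leverett} M. C. Leverett. Capillary behavior in porous solids. \emph{Trans. AIME} 142, 1941.
\bibitem{MetzgerKnabner} S. Metzger, P. Knabner. Homogenization of two-phase flow in porous media from pore to Darcy scale: a phase-field approach. \emph{Multiscale Model. Simul.} 19, 2021.
\bibitem{MikelicPaoli} A. Mikeli\'c, L. Paoli. On the derivation of the Buckley--Leverett model from the two fluid Navier--Stokes equations in a thin domain. \emph{Comput. Geosci.} 1, 1997.
\bibitem{Muskat} M. Muskat, M. W. Meres. The flow of heterogeneous fluids through porous media. \emph{Physics} 7, 1936.
\bibitem{PruessSimonett} J. Pr\"uss, G. Simonett. \emph{Moving Interfaces and Quasilinear Parabolic Evolution Equations}. Birkh\"auser, 2016.
\bibitem{RohdeWolff} C. Rohde, L. von Wolff. Homogenization of nonlocal Navier--Stokes--Korteweg equations for compressible liquid-vapor flow in porous media. \emph{SIAM J. Math. Anal.} 52, 2020.
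\bibitem{Schweizer} B. Schweizer. Homogenization of a fluid problem with a free boundary. \emph{Comm. Pure Appl. Math.} 53, 2000.
\bibitem{SolonnikovScadilov} V. A. Solonnikov, V. E. \v{S}\v{c}adilov. On a boundary value problem for a stationary system of Navier--Stokes equations. \emph{Proc. Steklov Inst. Math.} 125, 1973.
\bibitem{Tartar} L. Tartar. Incompressible fluid flow in a porous medium: convergence of the homogenization process. Appendix to E. Sanchez-Palencia, \emph{Non-Homogeneous Media and Vibration Theory}. Springer, 1980.
\bibitem{Whitaker} S. Whitaker. Flow in porous media II: the governing equations for immiscible, two-phase flow. \emph{Transp. Porous Media} 1, 1986.
\bibitem{WiedemannPeter} D. Wiedemann, M. A. Peter. Homogenisation of the Stokes equations for evolving microstructure. \emph{J. Differential Equations} 396, 2024.
\end{thebibliography}

\end{document}
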